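\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\LL{\mathcal{L}}
\def\PP{\mathcal{P}}
\def\source{\mathtt{s}}
\def\target{\mathtt{t}}
\def\last{\mathrm{last}}
\def\tail{\mathrm{tail}}
\def\dist{\mathrm{dist}}
\def\one{\mathbf{1}}
\def\Z{\mathbb{Z}}

\begin{document}

\title[Directed Line Graphs and the Moore Bound]{Directed Line Graphs and the Moore Bound in Fixed Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A directed graph with outdegrees at most~$d$ and diameter~$k$ has at most $1+d+\cdots+d^k$ vertices.
We show that this bound, the Moore bound, is asymptotically sharp for every fixed $d\geq 2$ as $k\to\infty$; the de~Bruijn, Kautz and Alegre graphs all miss it by a constant factor.
Our graphs are quotients of iterated line graphs, built from an integer matrix defined by Pascal's rule modulo~$d$.
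As a corollary we find the least diameter of a directed graph with $n$ vertices and outdegrees at most~$d$ for almost all~$n$, and the least mean distance up to an error tending to zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite directed graph, and write $\source(e)$ and $\target(e)$ for the vertices at which an edge~$e$ begins and ends. A \emph{walk} of length~$j$ is a sequence of edges $e_1\ldots e_j$ with $\target(e_i)=\source(e_{i+1})$ for $i<j$; a single vertex is a walk of length~$0$. The \emph{distance} $\dist(x,y)$ is the least length of a walk from~$x$ to~$y$, and the \emph{diameter} of~$G$ is the largest distance. We permit loops and multiple edges, which have no effect on distances.

The \emph{degree--diameter problem} for directed graphs asks for the largest number $n(d,k)$ of vertices in a graph of diameter at most~$k$ whose outdegrees are all at most~$d$. Throughout, $d\geq 2$. Counting the walks that leave a fixed vertex gives the \emph{Moore bound}
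	\[ n(d,k) \leq M(d,k) := 1+d+\cdots+d^k. \]
Equality never holds for $k\geq 2$, by theorems of Plesn\'ik and Zn\'am~\cite{PZ} and Bridges and Toueg~\cite{BT}. Kaur and Kumar~\cite{KK} recently showed that $n(d,k)\leq M(d,k)-2$ for $k\geq 3$.

The classical lower bounds come from the \emph{directed line graph} $\LL G$, whose vertices are the edges of~$G$ and whose edges are the walks of length~$2$. If every outdegree of~$G$ is~$d$, then passing to $\LL G$ preserves this property, multiplies the number of vertices by~$d$, and adds at most~$1$ to the diameter~\cite{FYA}. Iterating from one vertex with~$d$ loops yields the de~Bruijn graphs, with $d^k$ vertices. Iterating from the loopless complete graph on $d+1$ vertices yields the Kautz graphs~\cite{Kautz}, with $d^k+d^{k-1}$ vertices. For $d=2$ one does better with a $25$-vertex graph of Alegre, which gives $25\cdot 2^{k-4}$ vertices for $k\geq 4$. The Kautz and Alegre families are the largest examples we have found in the literature; see the survey~\cite{MS}, and also \cite{DSS,FS}. As $k\to\infty$ the three families reach the fractions
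	\[ 1-\frac1d, \qquad 1-\frac{1}{d^2}, \qquad \frac{25}{32} \]
of the Moore bound.

Levine~\cite{Levine} studied the spanning trees and sandpile groups of iterated line graphs, and singled out the Kautz graphs because their order is nearly maximal. Our main result determines the true maximum asymptotically.

\begin{theorem}
\label{main}
For every $d\geq 2$ there is a constant $C$ such that for all $k\geq 2$,
	\[ n(d,k) \geq \left(1-\frac{C}{(\log k)^{1/6}}\right) M(d,k). \]
In particular, $n(d,k)/M(d,k)\to 1$ as $k\to\infty$.
\end{theorem}

Since the Kautz graphs give $n(d,k)/M(d,k)>1-d^{-2}$ for all~$k$, it follows that
	\[ n(d,k) = (1-o(1))\,M(d,k) \qquad \text{as } d+k\to\infty, \]
with no restriction on the relative sizes of~$d$ and~$k$. For undirected graphs, Cames van Batenburg and Korsky~\cite{CK} have shown that the Moore bound is asymptotically sharp when the diameter is fixed and the degree grows. In the directed setting that regime is already covered by the de~Bruijn graphs, and the difficulty lies in small degree.

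In network design one usually prescribes the number~$n$ of vertices and tries to make the distances small. If all outdegrees are at most~$d$, then at most $M(d,j)$ vertices lie within distance~$j$ of any given vertex. So the diameter is at least
	\[ k(n) = \min\{k \,|\, M(d,k)\geq n\}, \]
and the \emph{mean distance} $n^{-2}\sum_{x,y}\dist(x,y)$ is at least
	\[ \mu(n) = \sum_{j=0}^{k(n)-1}\left(1-\frac{M(d,j)}{n}\right). \]

\begin{theorem}
\label{orders}
Fix $d\geq 2$. There are directed graphs $G_n$, with $n$ vertices and outdegrees at most~$d$, such that
\begin{enumerate}
\item[(i)] the diameter of $G_n$ equals $k(n)$ for all $n$ outside a set of natural density zero;
\item[(ii)] the mean distance of $G_n$ is $\mu(n)+o(1)$ as $n\to\infty$.
\end{enumerate}
\end{theorem}

The graphs of Imase and Itoh~\cite{II} have diameter at most $k(n)+1$ for every~$n$. The partial line graphs of Fiol and Llad\'o~\cite{FL}, applied to the Kautz and Alegre families, achieve $k(n)$ for many~$n$, but leave out a set of positive upper density.

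A \emph{generalized $p$-cycle} is a directed graph whose vertices are partitioned into sets $V_i$, $i\in\Z/p\Z$, so that each edge leads from some $V_i$ to $V_{i+1}$. For $p=2$ these are the bipartite directed graphs. Let $n_p(d,k)$ be the largest order of a generalized $p$-cycle with outdegrees at most~$d$ and diameter at most~$k$.

\begin{theorem}
\label{cycles}
For fixed $d\geq 2$ and $p\geq 1$, as $k\to\infty$,
	\[ n_p(d,k) = (1-o(1))\,\frac{p\,d^{k+1}}{d^p-1}. \]
\end{theorem}

The upper bound here is a known variant of the Moore bound. For it and for earlier constructions, see Fiol and Yebra~\cite{FY} in the bipartite case and G\'omez, Padr\'o and Perennes~\cite{GPP} in general.

The Kautz graphs come from the identity $I+A=J$, where $A$ is the adjacency matrix of the loopless complete graph and $J$ is the all-ones matrix. We replace this identity by the conditions
	\begin{equation} \label{relaxed} (I+A+\cdots+A^q)\,W\geq J, \qquad AW=WA^T, \end{equation}
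in which $W$ is an unknown matrix of nonnegative integers. Section~\ref{intertwiners} solves (\ref{relaxed}) with a matrix~$W$ whose entries are, on average, almost as small as possible. Section~\ref{quotients} turns any solution into a large graph of small diameter, by identifying vertices of an iterated line graph. The three theorems are deduced in section~\ref{distances}, and section~\ref{concluding} describes two problems that our construction leaves open.

\section{Intertwining Matrices}
\label{intertwiners}

Let $X$ be a \emph{balanced $d$-regular} directed graph, meaning that all indegrees and outdegrees equal~$d$. Let $V$ be its vertex set and $A$ its adjacency matrix, so that $A(u,u')$ counts the edges from~$u$ to~$u'$. Inequalities between matrices are entrywise. The \emph{density} $\rho(W)$ of a $V\times V$ matrix~$W$ is the average of its entries. The columns of~$A$ sum to~$d$, so $\rho(AW)=d\rho(W)$.

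An \emph{intertwiner} of~$X$ is a nonzero $V\times V$ matrix~$W$ of nonnegative integers such that $AW=WA^T$; that is,
	\[ \sum_{\source(e)=u} W(\target(e),v) = \sum_{\source(e)=v} W(u,\target(e)), \qquad u,v\in V. \]
Taking densities in (\ref{relaxed}) shows that $\rho(W)\geq 1/M(d,q)$. The aim of this section is to come close to equality.

The graph we use is a de~Bruijn graph equipped with a clock. Fix an integer $T\geq 2$, and take $\Z/d\Z$ as an alphabet. Set $\xi(1)=2$, and $\xi(a)=1$ for all other letters~$a$. A \emph{state} is a pair $u=(w,\sigma)$, where $w$ is a word extending infinitely to the left and $\sigma=\sigma(u)\in\Z/T\Z$ is the \emph{clock}. For a letter~$a$, put
	\[ ua = (wa,\ \sigma+\xi(a)). \]
Each state~$u$ has a unique expression $u=u^-a$, and we write $\last(u)=a$. Let $u^{(i)}$ be the result of applying the operation $u\mapsto u^-$ exactly $i$ times.

The graph $X_T$ is obtained by remembering only the clock and the last $2T$ letters. Its vertex set~$V$ has $Td^{2T}$ elements, and it has an edge from~$u$ to~$ua$ for each vertex~$u$ and letter~$a$. The edges entering a vertex are indexed by the letter just forgotten, so $X_T$ is balanced $d$-regular.

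\begin{prop}
\label{sparse}
Let $p$, $q$ and $T$ be positive integers such that $p$ divides~$q$ and $T\geq 2(p+q+1)$. Then $X_T$ has an intertwiner~$W$ satisfying
	\begin{equation} \label{covering} (I+A^p+A^{2p}+\cdots+A^q)\,W \geq J \end{equation}
and
	\[ \rho(W) = d^{-q}-d^{-q-p}+d^{-2q-p}+\frac{2(p+q+1)}{T}. \]
\end{prop}

The idea is to find matrices $Z_0=J,Z_1,Z_2,\ldots$ with $AZ_{\ell+1}=Z_\ell$, so that the sum in (\ref{covering}) telescopes when applied to $Z_q-Z_{q+p}$. For this difference to be nonnegative, the sequence $Z_\ell$ must be decreasing. Pascal's rule modulo~$d$ achieves this; the arrays obeying that rule are familiar in ergodic theory from an example of Ledrappier~\cite{Led}. The clock lets us stop the recursion after finitely many steps.

For states $u$ and $v$, let $\Phi(u,v)\in\{0,\ldots,T-1\}$ be the representative of $\sigma(u)+\sigma(v)$. Define $g(u,v)\in\Z/d\Z$ by
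	\[ g(u,v) = \begin{cases} 0, & \Phi(u,v)\leq 1 \\
	\last(u)+\last(v)+g(u^-,v)+g(u,v^-), & \Phi(u,v)\geq 2. \end{cases} \]
In the second case both $\Phi(u^-,v)$ and $\Phi(u,v^-)$ are smaller than $\Phi(u,v)$, by~$1$ or~$2$. By induction on~$\Phi$, the function~$g$ is well defined and symmetric, and $g(u,v)$ depends only on the two clocks and the last $\Phi(u,v)$ letters of~$u$ and~$v$. Now define~$f$ by
	\begin{equation} \label{deff} f(ua,vb) = a+b+g(u,v). \end{equation}
Since $f(u,vb)=\last(u)+b+g(u^-,v)$ and $f(ua,v)=a+\last(v)+g(u,v^-)$, we have Pascal's rule
	\begin{equation} \label{pascal} f(ua,vb) = f(u,vb)+f(ua,v) \qquad \text{if } \Phi(u,v)\geq 2. \end{equation}

For $0\leq \ell\leq T$, let
	\[ Z_\ell(u,v) = \begin{cases} 1, & f(u^{(i)},v^{(j)})=0 \text{ for all } i,j\geq 0 \text{ with } i+j=\ell-1 \\ 0, & \text{otherwise}. \end{cases} \]
In particular $Z_0=J$. The value $f(u,v)$ depends only on the clocks and the last $T$ letters of~$u$ and~$v$. Hence $Z_\ell(u,v)$ depends only on the clocks and the last $2T$ letters, and we may regard $Z_\ell$ as a $V\times V$ matrix.

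\begin{lemma}
\label{nested}
For $0\leq \ell<T$ we have
	\[ AZ_{\ell+1} = Z_\ell = Z_{\ell+1}A^T. \]
Moreover, $Z_{\ell+1}(u,v)\leq Z_\ell(u,v)$ whenever $\Phi(u,v)\geq 2\ell+4$.
\end{lemma}

\begin{proof}
Among the conditions defining $Z_{\ell+1}(ua,v)$, those with $i\geq 1$ are exactly the conditions defining $Z_\ell(u,v)$. The remaining one is $f(ua,v^{(\ell)})=0$, which by (\ref{deff}) holds for exactly one letter~$a$. Summing over~$a$ gives $AZ_{\ell+1}=Z_\ell$. The matrices $Z_\ell$ are symmetric, so the second equality follows by transposing.

Suppose that $\Phi(u,v)\geq 2\ell+4$ and $Z_{\ell+1}(u,v)=1$, and let $i+j=\ell-1$. Removing a letter lowers~$\Phi$ by at most~$2$, so $\Phi(u^{(i+1)},v^{(j+1)})\geq 2$. By (\ref{pascal}),
	\[ f(u^{(i)},v^{(j)}) = f(u^{(i+1)},v^{(j)})+f(u^{(i)},v^{(j+1)}) = 0. \]
Thus $Z_\ell(u,v)=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sparse}]
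Let $B(u,v)=1$ if $\Phi(u,v)<2(p+q+1)$, and $B(u,v)=0$ otherwise. Since $\Phi(ua,v)=\Phi(u,va)$ for every letter~$a$, we have $AB=BA^T$. Set
	\[ W = Z_q-Z_{q+p}+Z_{2q+p}+B. \]
Then $AW=WA^T$ by Lemma~\ref{nested}. The same lemma shows that $Z_{q+p}(u,v)\leq Z_q(u,v)$ wherever $B(u,v)=0$, so $W\geq 0$. Next,
	\[ \sum_{i=0}^{q/p} A^{ip}(Z_q-Z_{q+p}) = \sum_{i=0}^{q/p} (Z_{q-ip}-Z_{q+p-ip}) = J-Z_{q+p}. \]
As $A^qZ_{2q+p}=Z_{q+p}$ and all the other terms of the sum in (\ref{covering}) are nonnegative, (\ref{covering}) follows. Finally, $\rho(Z_\ell)=d^{-\ell}$ because $A^\ell Z_\ell=J$, and $\rho(B)=2(p+q+1)/T$ because each value of the clock occurs equally often in~$V$.
\end{proof}

We will also need to know that long walks in $X_T$ are evenly distributed.

\begin{lemma}
\label{mixing}
If $0<\delta<1$ and $r\geq 2T+dT^2\log(T/\delta)$, then every entry of $A^r$ is at least $(1-\delta)d^r/\#V$.
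\end{lemma}

\begin{proof}
Let $s=r-2T$. In a walk of length~$r$ between two given vertices, the last $2T$ letters are prescribed, and the only constraint on the first~$s$ letters is that the sum of their $\xi$-values be a given residue~$z$ modulo~$T$. The proportion of words of length~$s$ meeting this constraint is
	\[ \frac1T\sum_{\omega^T=1}\omega^{-z}\left(\frac{(d-1)\omega+\omega^2}{d}\right)^{s}. \]
For $\omega\neq 1$,
	\[ \left|\frac{d-1+\omega}{d}\right|^2 \leq 1-\frac{4(d-1)}{d^2}\sin^2\frac{\pi}{T} \leq 1-\frac{8}{dT^2}. \]
So the proportion is at least $(1-T\exp(-4s/dT^2))/T\geq (1-\delta)/T$. To finish, note that $d^s/T=d^r/\#V$.
\end{proof}

\section{Quotients of Iterated Line Graphs}
\label{quotients}

The iterated line graph $\LL^mX$ has the walks of length~$m$ in~$X$ as its vertices. Write $\tail(\gamma)$ for the walk~$\gamma$ with its first edge removed. Then $\LL^mX$ has an edge from~$\gamma$ to $\tail(\gamma)e$ for each edge~$e$ leaving the final vertex of~$\gamma$. In this section we merge the vertices of $\LL^mX$ into classes, in such a way that the outdegrees remain equal to~$d$ and the initial vertices of the walks in each class cover a column of an intertwiner.

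\begin{prop}
\label{assembly}
Let $X$ be a balanced $d$-regular directed graph with vertex set~$V$ and adjacency matrix~$A$, and let $W$ be an intertwiner of density~$\rho$. Let $0<\delta\leq 1/10$, and let $r\geq 1$ be an integer such that
	\begin{equation} \label{hypotheses} A^r \geq \frac{(1-\delta)d^r}{\#V}\,J \qquad\text{and}\qquad \delta d^r\geq \rho\,(\#V)^2. \end{equation}
Then for every integer $m\geq d^{24r/\delta}$ there is a directed graph~$G$, with all outdegrees equal to~$d$ and at least $(1-6\delta)d^m/\rho$ vertices, together with maps $\alpha,\beta$ from the vertices of~$G$ to~$V$, having the following property. If $t\geq 0$ and
	\[ (A^tW)(\alpha(x),\beta(y))>0, \]
then $G$ contains a walk of length $m+t$ from~$x$ to~$y$.
\end{prop}

Two ideas in the proof are borrowed from symbolic dynamics. Nonnegative integer matrices intertwining two adjacency matrices are used to construct new graphs in the finite equivalence theorem of Parry and in the work of Adler and Marcus~\cite{AM}. Cutting a sequence at the occurrences of a rare word is the standard method of markers. Both are described in the book of Lind and Marcus~\cite{LM}. We do not use any of the theorems proved there.

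Fix $X$, $W$, $\delta$ and $r$ as in the proposition. Writing $\one$ for the all-ones vector, we have $AW\one=WA^T\one=dW\one$. Since $A^r$ has positive entries, the Perron--Frobenius theorem shows that $W\one$ is a constant vector. The same applies to $W^T\one$. So all rows and columns of~$W$ have the same sum
	\[ c = \rho\,\#V>0. \]

Let $S$ be a set of walks of equal length. Its \emph{profile} is the vector in $\Z^V$ whose entry at~$u$ counts the walks in~$S$ that start at~$u$. Let $S^{+t}$ be the set of all walks obtained by adding $t$ edges at the beginning of a walk in~$S$. The profile of $S^{+t}$ is $A^t$ times the profile of~$S$. We call $S$ a \emph{core} if its profile is a column of~$W$.

\begin{lemma}
\label{cores}
If $K$ is a core, then $K^{+1}$ is a disjoint union of $d$ cores. If $S$ is any nonempty set of walks of equal length, then $S^{+r}$ contains at least $(1-2\delta)d^r\#S/c$ disjoint cores, and in particular at least one.
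\end{lemma}

\begin{proof}
Let $W_v$ denote column~$v$ of~$W$. The identity $AW=WA^T$ says that $AW_v=\sum_{\source(e)=v}W_{\target(e)}$, which gives the first assertion.

For the second, put $N=d^r\#S/(c\,\#V)$. By (\ref{hypotheses}), the profile of $S^{+r}$ is at least $(1-\delta)Nc\one$, and $\delta N\geq 1$. Since $c\one=\sum_vW_v$, we can choose $\lfloor(1-\delta)N\rfloor\geq(1-2\delta)N$ cores of profile~$W_v$ for each $v\in V$, all disjoint.
\end{proof}

By K\"onig's theorem, $A$ is a sum of~$d$ permutation matrices. We may therefore label the edges of~$X$ by $0,\ldots,d-1$ so that each label appears once among the edges leaving any vertex, and once among the edges entering it. Set
	\[ h=\lceil r/\delta\rceil, \qquad \lambda=3h+1, \]
and let $H$ be the least multiple of~$h$ with $H\geq r+\lambda d^\lambda/\delta$. Note that $h>r$, that $1/\delta\leq h$, and that $\lambda\leq 8r/\delta$. Hence
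	\begin{equation} \label{mlarge} r+H+\lambda \leq 2\lambda+\lambda hd^\lambda \leq \lambda^2d^\lambda \leq d^{3\lambda}\leq d^{24r/\delta}. \end{equation}

A walk $e_1\ldots e_j$ has a \emph{marker} at position~$i$ if the labels of $e_{i+1},\ldots,e_{i+\lambda}$ spell the word $0^{\lambda-1}1$. Two markers cannot overlap. We call a walk~$\gamma$
\begin{itemize}
\item \emph{clean} if it has no marker;
\item \emph{admissible} if it has no marker at any position $i\geq r$;
\item \emph{safe} if every walk in $\{\gamma\}^{+t}$ is clean, for all $0\leq t\leq h$.
\end{itemize}
Let $F_j$ be the set of admissible walks of length~$j$. A suffix of an admissible walk is admissible.

Adding at most~$r$ edges at the beginning of a clean walk yields an admissible walk. Adding one edge labeled~$1$ at the beginning of a clean walk yields a safe walk. Indeed, after at most~$h$ further edges are added, any marker would have to contain this edge among its first $h+1<\lambda$ edges, and these are labeled~$0$.

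\begin{lemma}
\label{partitions}
There are partitions $\PP_j$ of $F_j$, for $j\geq r$, with the following properties.
\begin{enumerate}
\item[(a)] Walks in the same class have the same final vertex. If $j>r$, their tails lie in the same class of $\PP_{j-1}$.
\item[(b)] Two walks in $F_j$ lie in the same class if they have a common suffix containing a marker.
\item[(c)] For $j\geq H$, two walks in $F_j$ lie in the same class if they have the same last $H$ edges.
\item[(d)] Every class contains a core.
\item[(e)] Let $j=ih+t\leq H$, where $i\geq 1$ and $r<t\leq h$. Then
	\[ \#\PP_j\geq (1-2\delta)N_j/c, \]
where $N_j$ is the number of walks of length~$j$ whose suffix of length $ih+1$ is safe.
\end{enumerate}
\end{lemma}

\begin{proof}
For $r\leq j\leq h$ all walks of length~$j$ are clean, and we classify them by their final vertex. Properties (a) and (b) are immediate, and (d) holds by Lemma~\ref{cores}, applied to a walk of length~$0$.

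Suppose that $i\geq 1$ and $ih\leq H$, that $\PP_{ih}$ has been constructed, and that each of its classes contains a core consisting of clean walks. For $C\in\PP_{ih}$ and $t\geq 1$, let
	\[ C(t)=C^{+t}\cap F_{ih+t}. \]
For fixed~$t$ these sets partition $F_{ih+t}$. Each of them contains a core. If $t\leq r$, this is because $K^{+t}\subset C(t)$ for any clean core $K\subset C$. If $t>r$, add $t-r$ edges labeled~$1$ at the beginning of a clean walk in~$C$. The resulting walk~$\gamma$ is clean, so $\{\gamma\}^{+r}\subset C(t)$, and Lemma~\ref{cores} applies.

Moreover, two walks in $F_{ih+t}$ with a common suffix containing a marker belong to the same set $C(t)$. Indeed, their suffixes of length~$ih$ either are equal or have a common suffix containing a marker, and $\PP_{ih}$ satisfies~(b).

If $ih=H$, we take the sets $C(t)$ as the classes of $\PP_{H+t}$ for all $t\geq 1$. Then (a)--(d) hold, and the construction is complete.

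If $ih<H$, we take the sets $C(t)$ as the classes of $\PP_{ih+t}$ for $1\leq t\leq r$, and we subdivide them as follows for $r<t\leq h$. Let $S_C$ be the set of safe walks in $C^{+1}$. It is nonempty, because $C$ contains a clean walk. The set $S_C^{+(t-1)}$ consists of clean walks, so it lies in $C(t)$. At stage $t=r+1$, use Lemma~\ref{cores} to choose at least $(1-2\delta)d^r\#S_C/c$ disjoint cores in $S_C^{+r}$, and call one of them \emph{special}. To pass from stage~$t$ to stage $t+1$, split $K^{+1}$ into $d$ cores for each chosen core~$K$. One of the $d$ cores arising from the special core becomes the new special core.

At stage~$t$, each chosen core other than the special one is a class of $\PP_{ih+t}$. All the other walks in $C(t)$ form a single class, the \emph{remainder}, which contains the special core. Thus every class contains a clean core, which gives (d) and allows the induction to continue from $\PP_{(i+1)h}$. Every walk in $C(t)$ that contains a marker lies in the remainder, which gives~(b).

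Property (a) is clear for $t\leq r+1$, so let $t>r+1$. The tails of the walks in a chosen core lie in one chosen core of the previous stage, hence in one class. The tails of the walks in the remainder lie in the previous remainder, because if $K$ is a chosen core that is not special, then $K^{+1}$ is a union of chosen cores that are not special.

Finally, for $r<t\leq h$ the set $C(t)$ is divided into at least
	\[ (1-2\delta)\,d^{t-1}\#S_C/c \]
classes. The sets $S_C$ partition the safe walks of length $ih+1$, so summing over~$C$ gives~(e).
\end{proof}

Now fix $m\geq d^{24r/\delta}$, so that $m\geq r+H+\lambda$ by (\ref{mlarge}). For a walk~$\gamma$ of length~$m$, let $j(\gamma)$ be the least position $j\geq r$ at which $\gamma$ has a marker, or~$\infty$ if there is none. Because markers do not overlap, for finite $j\geq r$ we have $j(\gamma)=j$ if and only if $\gamma$ has a marker at position~$j$ and its first~$j$ edges form an admissible walk. We write $\gamma\sim\gamma'$ in either of two cases:
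\begin{itemize}
\item $j(\gamma)=j(\gamma')=j<\infty$, the initial segments of length~$j$ lie in the same class of~$\PP_j$, and the last $m-j$ edges coincide;
\item $j(\gamma)=j(\gamma')=\infty$, and the last $H+\lambda$ edges coincide.
\end{itemize}
This is an equivalence relation, and equivalent walks have the same final vertex.

\begin{lemma}
\label{congruence}
If $\gamma\sim\gamma'$ and $e$ is an edge leaving their final vertex, then $\tail(\gamma)e\sim\tail(\gamma')e$.
\end{lemma}

\begin{proof}
Write $\eta=\tail(\gamma)e$, $\eta'=\tail(\gamma')e$ and $j=j(\gamma)$.

If $r<j<\infty$, then $j(\eta)=j(\eta')=j-1$, and the claim follows from Lemma~\ref{partitions}(a).

If $j=r$, then $\eta$ and $\eta'$ agree after their first $r-1$ edges, so $j(\eta)=j(\eta')$. If this value is infinite, then $\eta\sim\eta'$ since $m-r+1\geq H+\lambda$. If it is finite, then it is at least $r-1+\lambda$, because both walks have a marker at position $r-1$. The initial segments of length $j(\eta)$ then have a common suffix containing that marker, and Lemma~\ref{partitions}(b) applies.

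If $j=\infty$, then $\eta$ and $\eta'$ have the same last $H+\lambda$ edges, and among the positions $i\geq r$ only $m-\lambda$ can carry a marker. So either $j(\eta)=j(\eta')=\infty$ and we are done, or $j(\eta)=j(\eta')=m-\lambda$ and Lemma~\ref{partitions}(c) applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{assembly}]
The vertices of~$G$ are the equivalence classes of walks of length~$m$. For a class~$x$, let $\alpha(x)$ be the final vertex of its walks. For each edge~$e$ of~$X$ leaving $\alpha(x)$, draw an edge from~$x$ to the class of $\tail(\gamma)e$, where $\gamma\in x$. This is well defined by Lemma~\ref{congruence}, and every outdegree is~$d$. Any walk in~$X$ starting at $\alpha(x)$ lifts to a walk in~$G$ starting at~$x$. If the walk has length at least~$m$, then its lift ends at the class of its last~$m$ edges.

Every class~$y$ contains a core. If its walks have $j(\gamma)=j<\infty$, then $y$ is obtained by appending a fixed walk to all members of a class of~$\PP_j$. This does not change the profile, so Lemma~\ref{partitions}(d) applies. If $j(\gamma)=\infty$, then the common suffix of length $H+\lambda$ is clean. Extend it at the beginning by edges labeled~$1$ to a clean walk~$\zeta$ of length $m-r$. Then $\{\zeta\}^{+r}\subset y$, and Lemma~\ref{cores} applies.

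Choose $\beta(y)\in V$ so that $y$ contains a core of profile $W_{\beta(y)}$. If $(A^tW)(\alpha(x),\beta(y))>0$, then some walk of length~$t$ in~$X$ leads from $\alpha(x)$ to a vertex~$u$ with $W(u,\beta(y))>0$, and some walk in~$y$ starts at~$u$. Their concatenation lifts to a walk of length $m+t$ from~$x$ to~$y$.

It remains to count the vertices of~$G$. Call a walk $\gamma=e_1\ldots e_m$ \emph{good} if $j=j(\gamma)$ satisfies $2h<j\leq H$ and, on writing $j=ih+t$ with $1\leq t\leq h$, we have $t>r$ and the walk $e_t\ldots e_j$ is safe. For such a value of~$j$ there are at most $N_jd^{m-j-\lambda}$ good walks with $j(\gamma)=j$, and there are exactly $d^{m-j-\lambda}\#\PP_j$ classes of walks with $j(\gamma)=j$. By Lemma~\ref{partitions}(e), the number of vertices of~$G$ is at least $(1-2\delta)/c$ times the number of good walks.

Choose $\gamma$ uniformly from the $d^m\#V$ walks of length~$m$. Its labels are independent and uniform. For $r\leq j\leq H$, the probability that $j(\gamma)=j$ is
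	\[ \pi_j = d^{-\lambda}\,\frac{\#F_j}{d^j\,\#V}. \]
We have $\pi_j\leq d^{-\lambda}$, and $\pi_j$ is nonincreasing because $F_{j+1}\subset F_j^{+1}$. There are four ways for~$\gamma$ to fail to be good.

First, the probability that $j(\gamma)\leq 2h$ is at most $2hd^{-\lambda}\leq 1/h\leq\delta$.

Second, at least $d^\lambda/\delta$ of the positions $r,r+\lambda,r+2\lambda,\ldots$ are at most~$H$, and markers occur at these positions independently with probability $d^{-\lambda}$. So the probability that $j(\gamma)>H$ is at most $\exp(-1/\delta)\leq\delta$.

Third, for $2\leq i<H/h$, monotonicity gives
	\[ \sum_{t=1}^r\pi_{ih+t} \leq \frac rh\sum_{t=1}^h\pi_{(i-1)h+t}. \]
Summing over~$i$, the probability that $2h<j(\gamma)\leq H$ and $t\leq r$ is at most $r/h\leq\delta$.

Fourth, suppose that $t>r$ but $e_t\ldots e_j$ is not safe. This walk is clean, by the definition of $j(\gamma)$. So it begins with a suffix of a marker, of length at least $\lambda-h=2h+1$, and the edges $e_t,\ldots,e_{t+2h-1}$ are all labeled~$0$. The probability that this happens for some $t\leq h$ is at most $hd^{-2h}\leq 1/h\leq\delta$.

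Hence the number of vertices of~$G$ is at least
	\[ \frac{(1-2\delta)(1-4\delta)\,d^m\#V}{c} \geq \frac{(1-6\delta)\,d^m}{\rho}. \qedhere \]
\end{proof}

\section{Diameter and Mean Distance}
\label{distances}

Combining the two preceding sections gives the following statement, from which all three theorems follow.

\begin{prop}
\label{combined}
Fix $d\geq 2$ and $p\geq 1$. There is a constant~$C$ such that for all sufficiently large~$k$ there is a directed graph~$G$, with all outdegrees equal to~$d$ and at least
	\[ \left(1-\frac{C}{(\log k)^{1/6}}\right)\frac{d^k}{1-d^{-p}} \]
vertices, in which each ordered pair of vertices is joined by a walk whose length is at most~$k$ and congruent to~$k$ modulo~$p$.
\end{prop}

\begin{proof}
Implied constants in this proof depend only on~$d$ and~$p$. Given $0<\delta\leq 1/10$, let $q$ be the least positive multiple of~$p$ with $d^{-q}\leq\delta$, and set
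	\[ T=\left\lceil \frac{2(p+q+1)d^q}{\delta}\right\rceil, \qquad r=2T+\left\lceil dT^2\log(T/\delta)\right\rceil. \]
Let $W$ be the intertwiner of $X_T$ given by Proposition~\ref{sparse}. Its density satisfies
	\[ \rho\leq d^{-q}(1-d^{-p}+2\delta)\leq d^{-q}(1-d^{-p})(1+4\delta). \]
The first condition in (\ref{hypotheses}) holds by Lemma~\ref{mixing}. For the second, note that $\rho\leq 1$, that $1/\delta\leq T$, and that $r\geq 7T$, so
	\[ \rho\,(\#V)^2/\delta\leq T^3d^{4T}\leq d^{7T}\leq d^r. \]

We have $q=O(\log(1/\delta))$ and $T=O(\delta^{-2}\log(1/\delta))$, hence
	\[ r/\delta=O(\delta^{-5}\log^3(1/\delta))=O(\delta^{-6}). \]
Take $\delta=C_1(\log k)^{-1/6}$. If the constant $C_1$ is large enough, then for all sufficiently large~$k$ we have $\delta\leq 1/10$ and
	\[ d^{24r/\delta}\leq\sqrt{k}\leq k-q. \]
Proposition~\ref{assembly} with $m=k-q$ now gives a graph~$G$ with at least
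	\[ \frac{(1-6\delta)\,d^{k-q}}{\rho}\geq(1-10\delta)\,\frac{d^k}{1-d^{-p}} \]
vertices. For any two vertices $x$ and $y$, by (\ref{covering}) there is a $t\in\{0,p,2p,\ldots,q\}$ with $(A^tW)(\alpha(x),\beta(y))>0$. So there is a walk of length $k-q+t$ from~$x$ to~$y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Proposition~\ref{combined} with $p=1$, and use $M(d,k)<d^k/(1-d^{-1})$. Increasing~$C$ takes care of the finitely many remaining values of~$k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cycles}]
Let $k'=k-p+1$, with $k$ large. Consider a generalized $p$-cycle with at least two vertices, outdegrees at most~$d$ and diameter at most~$k$. All of its parts are nonempty. The distances from a vertex of $V_{i-k'}$ to the vertices of $V_i$ are congruent to~$k'$ modulo~$p$, so they are at most~$k'$. Hence
	\[ \#V_i\leq \sum_{j\geq 0}d^{k'-jp}=\frac{d^{k+1}}{d^p-1}, \]
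which proves the upper bound.

For the lower bound, take the graph~$G$ of Proposition~\ref{combined} with $k'$ in place of~$k$. Form a generalized $p$-cycle on the pairs $(x,i)$ with $i\in\Z/p\Z$, having an edge from $(x,i)$ to $(y,i+1)$ for each edge of~$G$ from~$x$ to~$y$. It has the required number of vertices. To travel from $(x,i)$ to $(y,i')$, choose $0\leq t<p$ with $t+k'\equiv i'-i$ modulo~$p$. Take $t$ arbitrary steps, and then follow a walk to~$y$ whose length is at most~$k'$ and congruent to~$k'$ modulo~$p$. The total length is at most~$k$.
\end{proof}

To reach every value of~$n$ we use the partial line graphs of Fiol and Llad\'o~\cite{FL}. We recall their construction, since we need to keep track of the sizes of balls. Let $b_j(G)$ be the minimum, over all vertices~$x$ of~$G$, of the number of vertices~$y$ with $\dist(x,y)\leq j$.

\begin{lemma}
\label{partial}
Let $G$ have $N$ vertices, diameter at most~$k$, and all outdegrees equal to~$d$. If $N\leq n\leq dN$, then there is a directed graph $G'$ with $n$ vertices, diameter at most $k+1$, and all outdegrees equal to~$d$, such that $b_j(G')\geq b_j(G)$ for all~$j$.
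\end{lemma}

\begin{proof}
Let $E$ be the edge set of~$G$. Choose $E'\subset E$ of size~$n$ containing an edge into every vertex. Choose a map $\theta:E\to E'$ which is the identity on~$E'$ and satisfies $\target(\theta(e))=\target(e)$ for all~$e$. The graph $G'$ has vertex set~$E'$, and an edge from~$e$ to $\theta(e')$ for each $e'\in E$ with $\source(e')=\target(e)$.

A walk $e_1\ldots e_j$ in~$G$ starting at $\target(e)$ gives a walk in~$G'$ through the vertices $e,\theta(e_1),\ldots,\theta(e_j)$. Walks with different final vertices give walks with different final vertices, so $b_j(G')\geq b_j(G)$. To reach $e'\in E'$ from~$e$, use a shortest walk from $\target(e)$ to $\source(e')$ followed by~$e'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{orders}]
Let $n\geq 2$ and $k=k(n)$, so that $M(d,k-1)<n\leq M(d,k)$. Write
	\[ N=n(d,k-1)=(1-\varepsilon_k)M(d,k-1). \]
By Theorem~\ref{main}, $\varepsilon_k\to 0$. Let $G$ be a graph with $N$ vertices and diameter at most $k-1$, with loops added so that all outdegrees equal~$d$. Since $N\geq d^{k-1}$, we have $N<n\leq d^2N$. If $n\leq dN$, let $G_n$ be the graph obtained from~$G$ by Lemma~\ref{partial}. Otherwise apply the lemma twice, first to get a graph with $dN$ vertices and then to get~$G_n$.

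In the first case $G_n$ has diameter~$k$. For given~$k$, the number of values of~$n$ in the second case is
	\begin{equation} \label{exceptions} M(d,k)-dN = 1+d\,\varepsilon_kM(d,k-1) = o(d^k). \end{equation}
As $n\geq d^{k(n)-1}$, summing (\ref{exceptions}) over $k\leq k(n)$ shows that only $o(n)$ integers up to~$n$ fall into the second case. This proves~(i).

For (ii), fix a vertex of~$G$, and let $s_j$ be the number of vertices at distance exactly~$j$ from it. Then $s_j/d^j$ is nonincreasing in~$j$, and therefore so is the weighted average $(s_0+\cdots+s_j)/M(d,j)$. This average equals $1-\varepsilon_k$ at $j=k-1$. Hence
	\[ b_j(G_n)\geq b_j(G)\geq(1-\varepsilon_k)M(d,j), \qquad j\leq k-1. \]
We also have $b_k(G_n)\geq\min(n,dN)$, so $1-b_k(G_n)/n=o(1)$ by (\ref{exceptions}), and $b_j(G_n)=n$ for $j>k$. The mean distance of $G_n$ is therefore at most
	\[ \sum_{j\geq 0}\left(1-\frac{b_j(G_n)}{n}\right) \leq \mu(n)+\frac{\varepsilon_k}{n}\sum_{j=0}^{k-1}M(d,j)+o(1). \]
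The last sum is at most $2M(d,k-1)<2n$, so the right side is $\mu(n)+o(1)$.
\end{proof}

\section{Concluding Remarks}
\label{concluding}

The definition of $n(d,k)$ restricts only the outdegrees, and our construction makes use of this freedom. The classes in Lemma~\ref{partitions} have unequal sizes, and some vertices of the resulting graphs have indegree greater than~$d$. The de~Bruijn and Kautz graphs, by contrast, are balanced $d$-regular. Does Theorem~\ref{main} remain true for balanced $d$-regular graphs? The graph $X_T$ is already balanced, so it would suffice to prove a balanced version of Proposition~\ref{assembly}.

The error term in Theorem~\ref{main} decays very slowly, and our graphs overtake the Kautz graphs only at diameters far too large for practical use. The logarithm arises because a marker is longer than the mixing time~$r$, so that one waits a time exponential in~$r$ to see it. We ask for the true order of magnitude of $1-n(d,k)/M(d,k)$ for fixed~$d$, and in particular whether it is bounded by a negative power of~$k$.

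\end{document}
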